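\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\1{\mathbf 1}
\def\W{\mathcal W}
\def\Bad{\mathrm{Bad}}
\def\Rel{\mathrm{Rel}}
\def\Out{\mathrm{Out}}
\def\Buf{\mathrm{Buf}}
\def\Port{\mathrm{Port}}

\begin{document}
\title{Symmetric exclusion in the plane:\\
a Berezinskii--Kosterlitz--Thouless transition at finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the simple symmetric exclusion process on the square lattice, started from the checkerboard configuration. We study the Hellinger affinity between its law at time $t$ and the law obtained by moving one particle from $x$ to $y$. This is the order parameter for strong-to-weak symmetry breaking. We prove that it decays exponentially in $|x-y|$ for small $t$, while for large $t$ it lies between two powers of $|x-y|$ whose exponents vanish as $t\to\infty$. This establishes the finite-time transition predicted by Hauser et al., and shows that the Markov length becomes infinite in finite time. The main step is an exact representation of the law of the process in terms of Gaussian integer currents on a weakly diluted lattice. We also treat more general initial conditions and the process on $\Z^2$.
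\end{abstract}

\section{Introduction}

\subsection{Model and motivation}

Let $\T_N=(\Z/N\Z)^2$. We label its sites by points of $\Z^2$ and write $|x-y|$ for the distance in the supremum norm. For $\eta\in\{0,1\}^{\T_N}$, let $\eta^{x,y}$ be $\eta$ with the values at $x$ and $y$ interchanged. The simple symmetric exclusion process $\{\eta_t;t\ge0\}$ has generator
\[
\mathcal Lf(\eta)=\sum_{\{x,y\}}\big[f(\eta^{x,y})-f(\eta)\big],
\]
where the sum runs over nearest-neighbour bonds. We start it from a deterministic configuration $\eta_0$ and denote the law of $\eta_t$ by $\mu_t$. Our object of study is
\begin{equation}\label{R}
R_t(x,y)=\sum_{\eta:\ \eta(x)=1,\ \eta(y)=0}\sqrt{\mu_t(\eta)\,\mu_t(\eta^{x,y})},\qquad x\ne y,
\end{equation}
which is symmetric in $x$ and $y$. It is small when an observer who knows $\eta_0$ and sees the whole final configuration can tell that a particle has been moved from $x$ to $y$. At small times the observer can count the particles inside a contour around $x$ that nothing has crossed. At large times such contours are rare, and the question is how well the count can still be reconstructed.

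Our main results are Theorems \ref{lower} and \ref{upper} below. They show that the decay of $R_t$ changes from exponential to algebraic as $t$ increases. Ordinary correlations decay exponentially at every fixed time and do not see this change.

In physics, \eqref{R} is called the fidelity or R\'enyi-1 correlator. It detects \emph{strong-to-weak symmetry breaking}, the situation in which a conserved charge is fixed globally but cannot be retrieved locally \cite{L25,W25}. The phenomenon has been observed in a Fermi gas \cite{Exp26}. For planar symmetric exclusion, Hauser et al.\ \cite{H26} predicted a transition of Berezinskii--Kosterlitz--Thouless (BKT) type at a finite time, on the basis of simulations and a replica field theory. Wang, Lloyd, Gopalakrishnan and Garratt \cite{WLGG26} gave further evidence, using simulations of a discrete-time version and an effective theory of random currents. To our knowledge, no proof was available.

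The closest rigorous results concern models with explicit weights. Fr\"ohlich and Spencer \cite{FS81} proved the BKT transition for the XY and Villain models; see also \cite{AHPS21}. It persists under dilution \cite{DG23,DEG26}. Garban and Sep\'ulveda \cite{GS24} found a transition of this type in a reconstruction problem for the Gaussian free field. The measure $\mu_t$, in contrast, has no explicit weights.

The quantity \eqref{R} also appears in hydrodynamic limit theory, since
\[
\sum_\eta\Big(\sqrt{\mu_t(\eta^{x,y})}-\sqrt{\mu_t(\eta)}\Big)^2=2\mu_t\big(\eta(x)\ne\eta(y)\big)-4R_t(x,y)
\]
is the Dirichlet form of a long exchange. The entropy method \cite{GPV88} controls it, on average, for $|x-y|\ll\sqrt t$. Here $t$ is fixed and $|x-y|\to\infty$. In this regime an approximate replacement of $\mu_t$ by a tractable measure does not suffice, because a fixed error per unit length already destroys a power law. We therefore construct an exact replacement, Theorem \ref{replace}, in which the errors become holes in a lattice.

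\subsection{The charge as seen from its neighbourhood}

For $r\ge1$ and $N>2r+2$, let $B=\{z:1\le|z-x|\le r\}$, and let $C$ be the complement of $B\cup\{x\}$. Put $p=\P(\eta_t(x)=1\mid\eta_t|_B)$ and
\[
Q_t(x,r)=\E\sqrt{p(1-p)},\qquad I_t(x,r)=I\big(\eta_t(x):\eta_t|_C\,\big|\,\eta_t|_B\big).
\]
The second quantity is a conditional mutual information. Its decay length in $r$ is the \emph{Markov length} \cite{SH25}. The number of particles is deterministic, so $I_t(x,r)=\E h(p)$, where $h$ is the binary entropy. We have
\begin{equation}\label{compare}
Q_t(x,r)^2\le I_t(x,r)\le2Q_t(x,r),\qquad R_t(x,y)\le Q_t(x,r)\quad\text{if }|x-y|>r.
\end{equation}
The first two inequalities follow from $p(1-p)\le h(p)\le2\sqrt{p(1-p)}$ and Jensen's inequality. For the last, group the terms of \eqref{R} according to $\eta|_B$ and use Cauchy--Schwarz. Relations of this kind go back to \cite{L25}.

\subsection{Main results: decay of the correlator}

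Call a configuration \emph{$\ell$-mixed} if every $\ell\times\ell$ square contains both a particle and a hole. The checkerboard is $2$-mixed.

\begin{theorem}{\bf(Power law at large times)}\label{lower}
For every $\ell\ge2$ and $a>0$ there is $t_0<\infty$ with the following property. For each $t>t_0$ there is $c=c(\ell,a,t)>0$ such that
\[
R_t(x,y)\ge c\,|x-y|^{-a}
\]
for all distinct $x,y\in\Z^2$, all $N\ge N_0(\ell,a,x,y)$ and all $\ell$-mixed $\eta_0$.
\end{theorem}

The upper bounds are much easier. The first of them shows that there is never true long-range order.

\begin{theorem}{\bf(Upper bounds)}\label{upper}
For every deterministic $\eta_0$, every $t\ge0$, $r\ge1$ and $N>2r+2$,
\[
Q_t(x,r)\le2\,r^{-1/(128(1+t))}\qquad\text{and}\qquad Q_t(x,r)\le\tfrac43\,(6\sqrt t)^r.
\]
\end{theorem}

\begin{corollary}{\bf(Transition at a finite time)}\label{cor}
Start from the checkerboard and let $N\to\infty$ through even integers. There is $t_c\in[1/36,\infty)$ such that $\limsup_NR_t(0,x)$ decays exponentially in $|x|$ for $t<t_c$ and does not for $t>t_c$. The quantity $\limsup_NI_t(0,r)$ decays exponentially in $r$ for $t<1/36$. For every $a>0$ and all sufficiently large $t$, there is $c>0$ such that
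\[
c\,r^{-2a}\le\liminf_NI_t(0,r)\le\limsup_NI_t(0,r)\le4\,r^{-1/(128(1+t))},\qquad r\ge1.
\]
\end{corollary}

\begin{remark}{\bf(The critical point)}
As in \cite{FS81}, a BKT transition means here that an exponential phase and an algebraic phase both exist. We do not prove that the algebraic phase begins exactly at $t_c$. Nor do we identify the true exponent, or the critical behaviour proposed in \cite{H26,WLGG26}.
\end{remark}

Section \ref{s2} proves Theorem \ref{lower} in three steps. \emph{Step 1):} Section \ref{s21} treats Gaussian integer currents on a diluted lattice. \emph{Step 2):} Section \ref{s22} shows how prescribed transpositions can be hidden in the stirring process. \emph{Step 3):} Sections \ref{s23} and \ref{s24} use them to hide a Gaussian current in the exclusion process. The proofs of the main results are completed in Section \ref{s25}. Section \ref{s3} gives extensions to larger regions, random initial conditions and the infinite lattice.

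\section{The hidden current method}\label{s2}

For a $\sigma$-field $\W$, let $R_t^\W$ be defined by \eqref{R} with $\mu_t$ replaced by the conditional law of $\eta_t$ given $\W$. By Cauchy--Schwarz,
\begin{equation}\label{concave}
R_t(x,y)\ge\E\,R_t^\W(x,y).
\end{equation}
We may therefore give the observer extra information. We will reveal so much that the remaining randomness is that of a Gaussian current.

A first use of \eqref{concave} is the following. For $s<t$ and $\rho<\infty$ there is $c>0$ such that, for all large $N$,
\begin{equation}\label{energy}
R_t(x,y)\ge c\,R_s(x',y')\qquad\text{if }x\ne y,\ x'\ne y',\ |x-x'|\le\rho,\ |y-y'|\le\rho.
\end{equation}
To see this, reveal the permutation $\pi$ of the sites produced by the swaps during $[s,t]$. The conditional correlator is $R_s(\pi^{-1}x,\pi^{-1}y)$. A bounded number of prescribed jumps carries $(x',y')$ to $(x,y)$, so $\P(\pi x'=x,\,\pi y'=y)\ge c$.

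\subsection{Gaussian currents}\label{s21}

Let $(V,E)$ be a finite graph with oriented edges. For a current $J\in\Z^E$, let $\partial J(u)$ be the net flow into $u$. Given summable weights $w_e:\Z\to[0,\infty)$, put
\[
Z_w(m)=\sum_{J:\ \partial J=m}\ \prod_{e\in E}w_e(J_e),\qquad m\in\Z^V.
\]
When all weights equal $q_\beta(j)=e^{-j^2/(2\beta)}$ we write $Z_E^\beta$, and we set
\[
g_E^\beta(u,v)=Z_E^\beta(\1_u-\1_v)\big/Z_E^\beta(0).
\]
By Poisson summation, $\lambda_\beta:=\min_\vartheta\sum_jq_\beta(j)e^{ij\vartheta}>0$. Fourier inversion then gives $Z_E^\beta(m)\le Z_E^\beta(0)$. It also identifies $g_E^\beta$ as the two-point function of the Villain model on $(V,E)$, with free boundary conditions and inverse temperature $\beta$. We use the following result of \cite{FS81}, where $E(V)$ is the set of nearest-neighbour edges of $V$.

\begin{proposition}{\bf(Fr\"ohlich--Spencer)}\label{FS}
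For every $a>0$ and all sufficiently large $\beta$ there is $c>0$ such that, along boxes $V\uparrow\Z^2$,
\[
\lim_Vg^\beta_{E(V)}(u,v)\ge c\,|u-v|^{-a}\qquad\text{for all }u\ne v.
\]
\end{proposition}

Parts (a) and (b) of the next lemma are forms of Ginibre's inequality \cite{G70}; for Gaussian weights see also \cite{RS17}. Part (c) follows the approach to dilution of \cite{DG23,DEG26}, where Wells' inequality is used. We give a common proof.

\begin{lemma}{\bf(Correlation inequalities)}\label{ginibre}
Let $\chi=\1_u-\1_v$.
\begin{itemize}
\item[(a)] $Z_E^\beta(m+\chi)+Z_E^\beta(m-\chi)\ge2g_E^\beta(u,v)Z_E^\beta(m)$ for every $m$.
\item[(b)] $g_E^\beta(u,v)$ is increasing in $E$.
\item[(c)] Let $S$ contain each edge independently with probability $p_\beta=\lambda_\beta/(\lambda_\beta+\sum_jq_\beta(j))$. Then $\E\,g^\beta_{E\setminus S}(u,v)\ge g_E^{\beta/2}(u,v)$.
\end{itemize}
\end{lemma}

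\begin{proof}
For two weights $w,w'$ on $\Z$ with $w'$ even, write $w\succ w'$ if the kernel
\[
k(i,j)=w\big(\tfrac{i+j}2\big)\,w'\big(\tfrac{i-j}2\big)\,\1\{i\equiv j\bmod2\}
\]
is positive semidefinite. Suppose that $w_e\succ w'_e$ for all $e$, with kernels $k_e$. Then
\[
\mathcal K(m_1,m_2)=\sum_{\partial J^1=m_1}\ \sum_{\partial J^2=m_2}\ \prod_ek_e(J^1_e,J^2_e)
\]
is positive semidefinite too. The change of variables $(J^1\pm J^2)/2$ gives $\mathcal K(m+m',m-m')=Z_w(m)Z_{w'}(m')$. Testing $\mathcal K$ on the difference of the unit vectors at $m+\chi$ and $m-\chi$, we obtain
\begin{equation}\label{gin}
\big[Z_w(m+\chi)+Z_w(m-\chi)\big]Z_{w'}(0)\ge2Z_w(m)Z_{w'}(\chi).
\end{equation}
For $w=w'=q_\beta$ the kernel equals $\sqrt{q_\beta(i)q_\beta(j)}$ on each parity class, so $q_\beta\succ q_\beta$. This proves (a). Deleting an edge amounts to giving it the weight $\1_0$, and $q_\beta\succ\1_0$ because the kernel is diagonal. So \eqref{gin} with $m=0$ proves (b).

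For (c) we claim that $q_\beta+\lambda_\beta\1_0\succ q_{\beta/2}$. On a parity class the kernel is
\[
\sqrt{q_\beta(i)q_\beta(j)}\;q_\beta\big(\tfrac{i-j}2\big)+\lambda_\beta\,q_{\beta/2}(i)\,\1\{j=-i\}.
\]
The quadratic form of the first term at $f$ is at least $\lambda_\beta\sum_iq_\beta(i)f(i)^2$, by the definition of $\lambda_\beta$. That of the second is at least $-\lambda_\beta\sum_iq_{\beta/2}(i)f(i)^2$. Since $q_{\beta/2}\le q_\beta$, the claim follows.

Now apply \eqref{gin} with $m=0$ and expand the weights. This gives $\E'g^\beta_{E\setminus S}\ge g_E^{\beta/2}$, where $\P'(S)$ is proportional to $\lambda_\beta^{|S|}Z^\beta_{E\setminus S}(0)$. For $e\notin S$, summing over $J_e$ shows that
\[
Z^\beta_{E\setminus S}(0)\le Z^\beta_{E\setminus(S\cup\{e\})}(0)\sum_jq_\beta(j).
\]
Hence under $\P'$ each edge belongs to $S$ with conditional probability at least $p_\beta$, given all the others. So $\P'$ dominates the product law, and (c) follows from (b).
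\end{proof}

\subsection{Hiding transpositions in the stirring process}\label{s22}

Fix $\ell$ and $a$, and choose $\beta$ so that Proposition \ref{FS} holds at $\beta/2$. The construction has three parameters: $\epsilon\in(0,1/14)$ and integers $M$ and $L$, to be chosen in this order. Put
\[
n=\Big\lfloor\frac{L^2}{5\ell^2}\Big\rfloor,\quad K=\lfloor\epsilon n\rfloor,\quad\theta=1-7\epsilon,\quad\delta=L^{-3},\quad T_1=L^M,\quad T_2=L^{M^2},
\]
and $t_0=\delta+T_1+T_2$. For $u\in\Z^2$ define the block $B_u=Lu+\{0,\dots,L-1\}^2$. We speak of \emph{vertices and edges} for the lattice of blocks, and of \emph{sites and bonds} for the original lattice. Let $V$ be a box of vertices. We take $N$ so large that the $(T_2+2L)$-neighbourhood of its blocks does not wrap around the torus. No constant below depends on $V$, $N$ or $\eta_0$.

Each bond rings at rate $2$, and at each ring a fair coin decides whether its endpoints exchange their contents. Let $\omega$ be the rings and coins in a time interval of length $T_1+T_2$, divided into two \emph{epochs} of lengths $T_1$ and $T_2$. Label the content of each site by its initial position. Let $\pi(\omega)$ map initial positions to final ones. Permutations act on configurations by moving contents. Two labels \emph{meet} when a bond rings while they occupy its endpoints.

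Reversing the coin at a meeting is a classical device, see \cite{DP91,M09}. We need it in the following form. A \emph{matching} is a set of disjoint pairs of sites.

\begin{lemma}{\bf(Coin reversal)}\label{flip}
Let $\mathcal M_1,\mathcal M_2$ be matchings. Let $\tau_i$ be the product of the transpositions of those pairs in $\mathcal M_i$ whose labels meet during epoch $i$ of $\omega$. There is a measure-preserving map $\Phi$, depending on the matchings, such that $\pi(\Phi\omega)=\pi(\omega)\tau_2\tau_1$.
\end{lemma}

\begin{proof}
Consider first one epoch and one matching. Reverse the coin at the first meeting of each pair that meets. This exchanges the later trajectories of the two labels and affects no other label. The first meetings are unchanged. Given the rings, the map is therefore an involution of the coin sequences, and it preserves their uniform law.

Let $\pi_1,\pi_2$ be the permutations of the two epochs. Apply this map to the first epoch with $\mathcal M_1$, and to the second with $\pi_1(\mathcal M_2)$. Given the first epoch, the modified second epoch has its original law, so the joint law is preserved. The resulting permutation is $(\pi_2\pi_1\tau_2\pi_1^{-1})(\pi_1\tau_1)=\pi_2\pi_1\tau_2\tau_1$.
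\end{proof}

Say that a pair of sites \emph{works} if its labels meet in both epochs and each stays within distance $T_2$ of its starting point. The second part of the next lemma is an inequality of Finner's type \cite{F92}.

\begin{lemma}{\bf(Meeting estimates)}\label{meet}
There is a universal $C_0$ such that, for $L$ large, a pair at distance at most $2L$ fails to work with probability at most $C_0/M$. If $X$ counts the failures among $k$ disjoint such pairs, then
\[
\E e^{\nu X}\le(1+C_0e^{2\nu}/M)^{k/2},\qquad\nu>0.
\]
\end{lemma}

\begin{proof}
The probability that a pair works is the same as on $\Z^2$. Until the labels meet, the difference of their positions is a simple random walk with rate $2$ in each direction. The meeting time is the time at which this walk hits the origin. Started from $z$, it avoids the origin up to time $T$ with probability at most $C\log(2+|z|)/\log T$. This follows by stopping the potential kernel on leaving the ball of radius $T^{1/4}$, see \cite{LL10}.

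The distance is at most $2L$ at the start of the first epoch. Its mean is at most $CT_1$ at the start of the second. With Jensen's inequality, the probability of no meeting is thus at most $C/M$ in each epoch. By Doob's inequality, a label travels farther than $T_2$ with probability at most $C/T_2$. This proves the first claim.

Let $f_i=e^\nu$ if pair $i$ fails, and $f_i=1$ otherwise. The positions of its labels, together with indicators of past meetings and escapes, form a finite Markov chain. Let $\mathcal L_i$ be its generator, which depends on the epoch. Let $h_i\ge1$ be the conditional expectation of $f_i^2$ given the state at time $s$, so that $(\partial_s+\mathcal L_i)h_i=0$.

A ring changes the states of at most two pairs. If it changes the values $h_i$ into $h_i'$, the inequality of arithmetic and geometric means gives
\[
\prod_i(h_i'/h_i)^{1/2}-1\le\frac12\sum_i(h_i'/h_i-1).
\]
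Summing over the transitions shows that $\prod_ih_i^{1/2}$ is a supermartingale. Hence $\E\prod_if_i\le\prod_i(\E f_i^2)^{1/2}$, which gives the second claim.
\end{proof}

For $L$ large, each block contains at least $4n$ particles and $4n$ holes of $\eta_0$. We can therefore choose the following pairwise disjoint classes of $n$ sites each:
\begin{itemize}
\item \emph{relays} $\Rel_u\subset B_u$, all occupied;
\item \emph{outputs} $\Out_u^i\subset B_u$ and \emph{buffers} $\Buf_u^i\subset B_u$, on which $\eta_0=i$, for $i=0,1$;
\item for each edge $e$, a \emph{port} $\Port_e$ of vacant sites in the block of its left or lower endpoint.
\end{itemize}
The eight \emph{partner classes} of $u$ are its outputs, its buffers and the ports of its four edges. A site $z$ in a partner class is \emph{good for $u$} if $\{z,r\}$ works for all but at most $\epsilon n$ sites $r\in\Rel_u$. Let $\Bad$ be the set of $u\in V$ for which some partner class has more than $\epsilon n$ sites that are not good for $u$.

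The range of dependence of $\Bad$ grows with $L$, so we adapt the sprinkling argument of \cite{LSS97}. Put $\Delta=(2T_2+1)^2$. Let $Y=\Bad\cup Y_0$, where $Y_0$ is independent of $\omega$ and contains each vertex of $V$ independently with probability $1/\Delta$.

\begin{lemma}{\bf(Bad blocks are sparse)}\label{sparse}
For every $\epsilon$ there is $M$ such that, for all large $L$,
\[
\P(u\in Y\mid Y\cap W)\le2/\Delta\qquad\text{for all }W\subset V,\ u\in V\setminus W.
\]
\end{lemma}

\begin{proof}
Take $\nu=2/\epsilon^2$ and $M\ge C_0e^{2\nu}$. We first show that
\begin{equation}\label{spread}
\P(A\subset\Bad)\le\kappa^{|A|},\qquad\kappa=(8e^{-n})^{1/2}.
\end{equation}
Choose $A'\subset A$ with $|A'|\ge|A|/2$ and no two vertices adjacent. Different vertices of $A'$ use disjoint classes. If $A'\subset\Bad$, each $u\in A'$ has a partner class that forms more than $\epsilon^2n^2$ failing pairs with $\Rel_u$. There are $8^{|A'|}$ choices of these classes.

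For a fixed choice, the pairs split into $n$ matchings of size $n|A'|$. Let $\bar X$ be the average number of failures in these matchings. By convexity and Lemma \ref{meet}, $\E e^{\nu\bar X}\le2^{n|A'|/2}$. Hence $\P(\bar X>\epsilon^2n|A'|)\le e^{-n|A'|}$, and \eqref{spread} follows.

Since $\Delta$ is polynomial in $L$, we have $\kappa\le\Delta^{-8}\le e^{-20}$ for $L$ large. We prove by induction on $|W|$ that
\begin{equation}\label{ind}
\P(A\subset\Bad\mid Y\cap W)\le\kappa^{|A|/2}\qquad\text{if }A\cap W=\emptyset.
\end{equation}
Taking $A=\{u\}$ then gives the lemma.

Let $W'$ be the set of vertices of $W$ within distance $T_2$ of $A$, so that $|W'|\le\Delta|A|$. Let $\P'$ be the law conditioned on $Y\cap(W\setminus W')$. Whether a pair works depends only on the rings within distance $T_2+1$ of it. So $\P'(A\subset\Bad)\le\kappa^{|A|}$ by independence, and we may assume $W'\ne\emptyset$. For $S\subset W'$, the geometric mean of this bound and the induction hypothesis gives
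\[
\P'(A\cup S\subset\Bad)\le\kappa^{3|A|/4+|S|/4}.
\]
Fix $W_1\subset W'$. Summing over $S=\Bad\cap W_1$, we get
\[
\P'(A\subset\Bad,\ Y\cap W'=W_1)\le\kappa^{3|A|/4}\big(\Delta^{-1}+\kappa^{1/4}\big)^{|W_1|}\le\big(e\kappa^{3/4}\big)^{|A|}\Delta^{-|W_1|}.
\]
On the other hand, we can require $W_1\subset Y_0$ and apply the induction hypothesis to the vertices of $W'\setminus W_1$ one at a time. This gives
\[
\P'(Y\cap W'=W_1)\ge\Delta^{-|W_1|}(1-2/\Delta)^{\Delta|A|}\ge\Delta^{-|W_1|}e^{-4|A|}.
\]
The ratio is at most $(e^5\kappa^{3/4})^{|A|}\le\kappa^{|A|/2}$, which proves \eqref{ind}.
\end{proof}

\subsection{Construction of the process}\label{s23}

We sample a current $G_e$ on each edge and try to transport $G_e$ particles along it. Currents of size at most $K$ are transported by Lemma \ref{flip}. Larger currents cannot be discarded, since Lemma \ref{ginibre} needs exactly Gaussian weights. They are transported by rapid swaps during an initial window $[0,\delta]$. A current $j$ then costs a factor $e^{-CL|j|\log|j|}$. For $|j|>K$ this is far larger than $q_\beta(j)$, because $K$ is of order $L^2$.

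The variables attached below to different edges and vertices are independent of each other and of $(\omega,Y)$.

\paragraph{Edge variables.}
For an edge $e$ of $V$, let $s_e$ be the rate-one Poisson swap times in $[0,\delta]$ on the $L$ bonds joining its two blocks. Fix a middle bond among these, and call its endpoints \emph{gates}. For $|j|\le K$, let $\mathcal S_j$ be the event that $s_e$ is empty. For $|j|>K$, let $\mathcal S_j$ be the event that $s_e$ consists of exactly $|j|$ swaps, all on the middle bond, with the $i$th one in the window
\[
\big((i-\tfrac23)\,\delta/|j|,\ (i-\tfrac13)\,\delta/|j|\big).
\]
We call these swaps \emph{crossings}. With the constant $C_1=C_1(\epsilon,\ell)$ of Lemma \ref{plan} below, define
\begin{equation}\label{w}
\phi(j)=\theta^{2|j|}\times\begin{cases}1,&|j|\le K,\\ e^{-C_1L|j|\log|j|},&|j|>K,\end{cases}
\qquad w(j)=\frac{\gamma\,q_\beta(j)}{\theta^{|j|}\phi(j)^2}.
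\end{equation}
Here $\gamma\le1$ is fixed by $\sum_{|j|\le K}w(j)=e^{-L\delta}=\P(\mathcal S_0)$. For $L$ large and all $|j|>K$, the Gaussian factor gives
\[
w(j)+w(-j)\le e^{-L\delta}\big(\delta/(3|j|)\big)^{|j|}=\P(\mathcal S_j).
\]
We can therefore couple $s_e$ with a variable $G_e\in\Z\cup\{\dagger\}$ so that, for $j\in\Z$, we have $\P(G_e=j)=w(j)$ and $G_e=j$ implies $s_e\in\mathcal S_j$.

If $G_e\in\Z$, we call $e$ \emph{small} when $|G_e|\le K$ and \emph{large} otherwise. For a small edge, choose a uniform subset $A_e\subset\Port_e$ of size $|G_e|$. In all other cases put $A_e=\emptyset$.

\paragraph{Vertex variables.}
Each vertex $u$ carries the rate-one swap times in $[0,\delta]$ on the bonds inside $B_u$. It also carries a uniform variable from which the following choices are drawn.

Call $u$ \emph{admissible} if it is not on the boundary of $V$, none of its edges has the value $\dagger$, and its net inflow $m_u=\partial G(u)$ satisfies $|m_u|\le K$. For such $u$, let $b_u$ be the net inflow through large edges, so that $|b_u|\le5K$. Choose a uniform set $D_u$ of size $|m_u|$, inside $\Out_u^0$ if $m_u\ge0$ and inside $\Out_u^1$ otherwise. Independently, choose a uniform set $D'_u$ of size $|b_u|$, inside $\Buf_u^0$ if $b_u\ge0$ and inside $\Buf_u^1$ otherwise.
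\begin{itemize}
\item The \emph{sinks} of $u$ are the sites of $A_e$ for the edges whose current leaves $u$, the sites of $D_u$ if $m_u>0$, and those of $D'_u$ if $b_u<0$.
\item The \emph{sources} of $u$ are the sites of $A_e$ for the edges whose current enters $u$, the sites of $D_u$ if $m_u<0$, and those of $D'_u$ if $b_u>0$.
\end{itemize}
The net inflow through small edges is $m_u-b_u$, so there are as many sinks as sources. Their common number is
\[
k=\frac12\Big(\sum_{e\ni u\text{ small}}|G_e|+|m_u|+|b_u|\Big)\le\min\Big\{5K,\ \sum_{e\ni u}|G_e|\Big\}.
\]
List the sinks $y_1,\dots,y_k$ and the sources $z_1,\dots,z_k$ in a fixed order. Choose distinct $r_1,\dots,r_k\in\Rel_u$ uniformly. Put the pairs $\{r_i,y_i\}$ in $\mathcal M_1$ and the pairs $\{r_i,z_i\}$ in $\mathcal M_2$.

Doing this for all admissible vertices produces two matchings. Indeed, a site of a port is a sink of at most one vertex and a source of at most one vertex.

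\paragraph{The process.}
Put independent rate-one swap times in $[0,\delta]$ on all remaining bonds, which we call \emph{exterior}. Starting from $\eta_0$, the swaps in $[0,\delta]$ produce a configuration $\zeta$. After time $\delta$ use the stirring $\Phi\omega$ of Lemma \ref{flip}.

The matchings and the early swaps are jointly independent of $\omega$. So, given them, $\Phi\omega$ has the law of $\omega$. We have thus constructed the exclusion process up to time $t_0$, and
\begin{equation}\label{eta}
\eta_{t_0}=\pi(\omega)\,\tau_2\tau_1\zeta.
\end{equation}

The next lemma gives the cost of passing large currents through a block. A crossing is \emph{correct} if it moves a particle in the direction of the current. Let $\alpha=e^{-2L(L-1)\delta}$ be the probability that no swap occurs inside a given block during $[0,\delta]$.

\begin{lemma}{\bf(Transport of large currents)}\label{plan}
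There is $C_1=C_1(\epsilon,\ell)$ such that the following holds for $L$ large. Let $u$ be admissible, and fix its choices and the variables of its edges. There is an event $\mathcal P_u$ for the swaps inside $B_u$, of probability at least
\[
\alpha\prod_{e\ni u\text{ \rm large}}e^{-C_1L|G_e|\log|G_e|},
\]
on which two properties hold.
\begin{itemize}
\item[(i)] Suppose that all earlier crossings at $u$ were correct. Then just before a crossing, its gate in $B_u$ is occupied if the current leaves $u$ and vacant if it enters $u$.
\item[(ii)] If all crossings at $u$ are correct, then $\zeta|_{B_u}$ is $\eta_0|_{B_u}$ with the values on $D'_u$ flipped.
\end{itemize}
\end{lemma}

\begin{proof}
If $u$ has no large edge, let $\mathcal P_u$ be the event that there is no swap inside $B_u$. Otherwise let $J=\max_{e\ni u}|G_e|>K$. We prescribe a sequence of swaps, computed under the assumption that all crossings are correct.

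The number of crossings on a large edge $e$ up to time $s$ differs from $|G_e|s/\delta$ by at most one. So the number of particles in $B_u$ always stays within $|b_u|+4\le5K+4$ of its initial value. In particular, there are always both particles and holes outside the four gates.

Divide $[0,\delta]$ into $24J$ equal slots and assign them cyclically to the four gates. Each crossing window is preceded by a gap of length at least $\delta/(3J)$ which meets no window of the same edge. This gap is at least eight slots long, so it contains a slot of the corresponding gate. In that slot, if necessary, transpose the gate with a non-gate site that has the required value. This takes at most $8L$ swaps along a path in $B_u$ avoiding the other gates. Crossings at the other gates do not interfere, and (i) follows.

The last slot comes after all the windows. At that point the block has gained exactly $b_u$ particles. At most $L^2$ further transpositions give (ii).

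Let $\mathcal P_u$ be the event that exactly these swaps occur, in the prescribed slots and order. Its probability is $\alpha$ times one factor for each slot. A slot with $j$ swaps contributes $(\delta/(24J))^j/j!$, where $j\le8L^3$. The total number of swaps is at most $8L(4J+L^2)$. Since $J>K\ge c(\epsilon,\ell)L^2$, the probability is at least $\alpha e^{-C_1LJ\log J}$.
\end{proof}

\subsection{An exact replacement theorem}\label{s24}

We now mark the places where the transport succeeds. The marks depend on $\omega$, but they have no influence on the process. Give each edge and each vertex one more uniform variable, used for a random test.

Consider an edge $e$ with $G_e\ne\dagger$ and no endpoint in $Y$. At least $(1-2\epsilon)n$ sites of $\Port_e$ are good for both endpoints. Drawing the sites of $A_e$ one at a time, we see that all of them have this property with probability at least $\theta^{|G_e|}$. Call $e$ \emph{open} if this happens and $e$ passes its test. We choose the probability of passing so that
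\begin{equation}\label{open}
\P(e\text{ is open}\mid\omega,Y,G_e,s_e)=\theta^{|G_e|}.
\end{equation}
No other edge is open.

Consider next an admissible vertex $u$ whose four edges are open, and suppose that all sites of $D_u$ are good for $u$. All sites of $D'_u$ are good for $u$ with probability at least $\theta^{|b_u|}$. In that case each relay $r_i$ has at least $(1-2\epsilon)n-5K\ge\theta n$ possible values for which both $\{r_i,y_i\}$ and $\{r_i,z_i\}$ work.

Say that such a vertex \emph{succeeds} if the sites of $D'_u$ are good, its $2k$ pairs work, $\mathcal P_u$ occurs, and it passes its test. We have $|b_u|+k\le2\sum_{e\ni u}|G_e|$. By Lemma \ref{plan}, we can thus choose the probability of passing so that
\begin{equation}\label{success}
\P(u\text{ succeeds}\mid\omega,Y,\text{edge variables},D_u)=\alpha\prod_{e\ni u}\phi(G_e).
\end{equation}
All vertices that do not succeed are said to \emph{fail}. These include the boundary vertices of $V$.

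Let $F$ consist of the failed vertices and of all vertices joined to them by a path of large edges. Let $U$ consist of $F$ and its neighbours in $V$. Let $E$ be the set of edges with both endpoints in $V\setminus U$. Finally, let $\W$ be generated by
\begin{itemize}
\item $\omega$, $Y$, $U$ and the exterior swaps;
\item the variables of the vertices in $U$ and of the edges touching $U$.
\end{itemize}
For $u\in V\setminus U$, let $m^0_u$ be the net inflow through edges touching $U$. It is $\W$-measurable.

Call a family $D=(D_u)_{u\in V\setminus U}$ \emph{allowed} if each $D_u$ consists of at most $K$ sites good for $u$, all in $\Out_u^0$ or all in $\Out_u^1$. Put $m_u(D)=|D_u|$ in the first case and $m_u(D)=-|D_u|$ in the second.

\begin{theorem}{\bf(Replacement by Gaussian currents)}\label{replace}
There is a $\W$-measurable configuration $\sigma$, equal to $\eta_0$ on the outputs of the vertices of $V\setminus U$, such that
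\[
\eta_{t_0}=\pi(\omega)\,\sigma^D.
\]
Here $\sigma^D$ is $\sigma$ with the values on $\bigcup_{u\in V\setminus U}D_u$ flipped. Given $\W$, the family $D$ is allowed, and its law on allowed families is
\begin{equation}\label{law}
\P(D\mid\W)\ \propto\ Z_E^\beta\big(m(D)-m^0\big)\prod_{u\in V\setminus U}\binom n{|D_u|}^{-1}.
\end{equation}
\end{theorem}

\begin{proof}
\emph{The window $[0,\delta]$.} Every vertex of $V\setminus F$ succeeds, and its large edges lead to vertices of $V\setminus F$. Its other edges are small and carry no swaps. By induction over time and Lemma \ref{plan}(i), all crossings between vertices of $V\setminus F$ are correct. For $u\in V\setminus F$ it follows that $\zeta|_{B_u}$ is $\eta_0|_{B_u}$ flipped on $D'_u$. The rest of the torus exchanges nothing with these blocks, and all its swaps are revealed. So $\zeta$ is $\W$-measurable there.

\emph{The transpositions.} Let $u\in V\setminus U$. Neither $u$ nor any of its neighbours is in $F$. In $\zeta$ the relays of these vertices are therefore occupied, and the sinks of $u$ and the ports of its edges are vacant. All pairs of these vertices work.

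Hence $\tau_1$ fills the sinks of $u$ and empties its chosen relays. After $\tau_1$ all sources of $u$ are occupied: those in ports have been filled by the neighbours, and the others were occupied in $\zeta$. Then $\tau_2$ empties the sources and refills the relays.

Let $\Lambda$ be the union of the relays, outputs and buffers of the vertices in $V\setminus U$ and the ports of the edges in $E$. We have shown that on $\Lambda$ the configuration $\tau_2\tau_1\zeta$ is $\eta_0$ flipped on $\bigcup D_u$.

Outside $\Lambda$, the configuration $\zeta$ is $\W$-measurable. The pairs of the vertices in $U$ are revealed and do not touch $\Lambda$. The pairs of the other vertices act outside $\Lambda$ only by filling a revealed set $A_e$ in $\tau_1$, or by emptying one in $\tau_2$. So $\tau_2\tau_1\zeta$ is $\W$-measurable outside $\Lambda$. With \eqref{eta}, this proves the first claim.

\emph{The conditional law.} Fix $U_0\subset V$. Condition on $\omega$, $Y$, the exterior swaps, and the variables of the vertices in $U_0$ and of the edges touching $U_0$. These data determine which vertices of $U_0$ fail. They also determine whether the large-edge clusters of those vertices, together with their neighbours, make up exactly $U_0$. To see this, explore the clusters and stop if the exploration leaves $U_0$. The event $\{U=U_0\}$ is the intersection of this condition with the event that all vertices of $V\setminus U_0$ succeed.

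Under this conditioning the remaining variables still have their product law. Fix a current $J$ on the set $E$ of edges not touching $U_0$, and an allowed $D$. Consider the probability that $G=J$ on $E$ and that all vertices of $V\setminus U_0$ succeed, with output sets $D$. By \eqref{open} and \eqref{success}, it equals
\[
\1\{\partial J=m(D)-m^0\}\ \prod_{e\in E}w(J_e)\,\theta^{|J_e|}\phi(J_e)^2\prod_{u\in V\setminus U_0}\binom n{|D_u|}^{-1}
\]
times a factor that depends on neither $J$ nor $D$. By \eqref{w}, the factor of the edge $e$ is $\gamma q_\beta(J_e)$. Summing over $J$ gives \eqref{law}.
\end{proof}

It remains to show that $E$ contains most edges. Let $V'$ be $V$ with its two outer layers removed. Fix distinct $u,v\in V'$, and let $\mathcal N$ consist of $u$, $v$ and their neighbours. Let $\mathcal E$ be the event that
\begin{itemize}
\item no vertex in or adjacent to $\mathcal N$ belongs to $Y$;
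\item $G_e=0$ on all edges touching $\mathcal N$;
\item there is no swap inside the blocks of $\mathcal N$ during $[0,\delta]$.
\end{itemize}
On $\mathcal E$ the tests of these edges and vertices are passed with probability one. So the vertices of $\mathcal N$ succeed and have no large edges. Consequently $u,v\notin U$ and $D_u=D_v=\emptyset$.

\begin{lemma}{\bf(The dilution is weak)}\label{dilute}
One can choose $\epsilon$, $M$, $L$ and $c>0$, depending only on $\beta$ and $\ell$, such that
\[
\E\big[g_E^\beta(u,v)\,\1_{\mathcal E}\big]\ge c\,g^{\beta/2}_{E(V')}(u,v).
\]
\end{lemma}

\begin{proof}
We use the theorem of Liggett, Schonmann and Stacey \cite{LSS97}. It states that, for a given finite range of dependence and a given $p>0$, a random set of vertices or edges of $\Z^2$ with small enough marginals is dominated by a Bernoulli set of density $p$.

Choose $p_2>0$ so that the set of edges with an endpoint within graph distance $2$ of a Bernoulli vertex set of density $2p_2$ is dominated by a Bernoulli edge set of density $p_\beta$. Then choose $p_1>0$ so that every $1$-dependent vertex set with marginals at most $p_1$ is dominated by a Bernoulli set of density $p_2$.

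Let $X$ be the set of non-boundary vertices that are neither in nor adjacent to $Y$, and that fail or have a large edge. Given $(\omega,Y)$, this set is $1$-dependent. For a non-boundary vertex $z$ that is neither in nor adjacent to $Y$,
\begin{equation}\label{prob}
\P(z\notin X\mid\omega,Y)\ge\alpha\Big(\sum_{|j|\le K/4}w(j)\,\theta^{4|j|}\Big)^4.
\end{equation}
Here one factor $\theta^{|j|}$ comes from \eqref{open}, two from \eqref{success}, and one from the requirement that the sites of $D_z$ be good. Conditioning further on $\mathcal E$ preserves both the $1$-dependence and \eqref{prob}.

As $L\to\infty$, the right-hand side of \eqref{prob} tends to
\[
\Big(\sum_jq_\beta(j)\,\theta^{-|j|}\Big/\sum_jq_\beta(j)\,\theta^{-5|j|}\Big)^4,
\]
which tends to $1$ as $\epsilon\to0$. Fix $\epsilon$ so that this expression exceeds $1-p_1$. Take $M$ from Lemma \ref{sparse}. Then take $L$ so large that all previous statements apply, the right-hand side of \eqref{prob} exceeds $1-p_1$, and $2/\Delta\le p_2$.

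By Lemma \ref{sparse} and independence, $\P(\mathcal E)\ge c$. The same lemma shows that, given $\mathcal E$, the set $Y$ is dominated by a Bernoulli set of density $p_2$. So, given $\mathcal E$, the set $X\cup Y$ is dominated by one of density $2p_2$.

Every non-boundary vertex of $F$ is in $X$, in $Y$ or adjacent to $Y$. Hence every edge of $E(V')\setminus E$ has an endpoint within graph distance $2$ of $X\cup Y$. Given $\mathcal E$, these edges are therefore dominated by a Bernoulli set of density $p_\beta$. Parts (b) and (c) of Lemma \ref{ginibre} finish the proof.
\end{proof}

\subsection{Proofs of Theorems \ref{lower} and \ref{upper}}\label{s25}

\begin{proof}[Proof of Theorem \ref{lower}]
Choose distinct vertices $u,v$ such that $x\in B_u$ and $y$ lies in $B_v$ or in a block adjacent to it. Then $|u-v|\le3|x-y|$. By Proposition \ref{FS} we can take $V$ so large that $g^{\beta/2}_{E(V')}(u,v)\ge c|x-y|^{-a}$.

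Condition on $\W$ and suppose that $u,v\notin U$. Since $u,v\notin Y$, we can choose sites $o_u^i\in\Out_u^i$ good for $u$ and $o_v^i\in\Out_v^i$ good for $v$, for $i=0,1$. Given an allowed $D$ with $D_u=D_v=\emptyset$, define $D^\pm$ by changing these two sets to
\[
(D_u^+,D_v^+)=(\{o_u^0\},\{o_v^1\}),\qquad(D_u^-,D_v^-)=(\{o_u^1\},\{o_v^0\}).
\]
Then $m(D^\pm)=m(D)\pm(\1_u-\1_v)$. By \eqref{law} and Lemma \ref{ginibre}(a),
\[
\P(D^+\mid\W)+\P(D^-\mid\W)\ge2n^{-2}g_E^\beta(u,v)\,\P(D\mid\W).
\]
As $g_E^\beta\le1$, it follows that
\[
\sum_\pm\sqrt{\P(D\mid\W)\,\P(D^\pm\mid\W)}\ge n^{-1}g_E^\beta(u,v)\,\P(D\mid\W).
\]
Each of $\sigma^{D^\pm}$ is obtained from $\sigma^D$ by moving one particle between two of the chosen sites. Writing $\pi=\pi(\omega)$ and summing over $D$, we get
\[
R^\W_{t_0}(\pi o_u^0,\pi o_v^1)+R^\W_{t_0}(\pi o_u^1,\pi o_v^0)\ge n^{-1}g_E^\beta(u,v)\,\P(D_u=D_v=\emptyset\mid\W).
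\]
A good site belongs to a pair that works, so $\pi$ moves it by at most $T_2$. The left-hand side is thus at most $\sum R^\W_{t_0}(x',y')$. Here the sum runs over distinct sites $x'$ and $y'$ within distance $T_2$ of $B_u$ and $B_v$, respectively. Taking expectations and using \eqref{concave} and Lemma \ref{dilute},
\[
\sum_{x',y'}R_{t_0}(x',y')\ge n^{-1}\E\big[g_E^\beta(u,v)\1_{\mathcal E}\big]\ge c\,|x-y|^{-a}.
\]
The number of terms is bounded in terms of $\ell$ and $a$. For $t>t_0$, the theorem now follows from \eqref{energy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
For a configuration $\xi$ on $B$, write $\mu(i,\xi)=\P(\eta_t(x)=i,\ \eta_t|_B=\xi)$. Then $Q_t(x,r)=\sum_\xi\sqrt{\mu(1,\xi)\mu(0,\xi)}$.

For the first bound we use the logarithmic test function of McBryan and Spencer \cite{MS77}. Put
\[
\psi(z)=\nu\log_+\frac{r+1}{|z-x|+1},\qquad\nu=\frac1{32(1+t)},\qquad f=\sum_z\psi(z)\eta_t(z).
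\]
The function $\psi$ is supported in $B\cup\{x\}$, and filling $x$ increases $f$ by $\psi(x)$. By Cauchy--Schwarz,
\[
Q_t(x,r)\le e^{-\psi(x)/2}\big(\E e^f\ \E e^{-f}\big)^{1/2}.
\]
Let $\psi_s$ be $\psi$ evolved by the discrete heat equation for time $t-s$, and let $f_s(\eta)=\sum_z\psi_s(z)\eta(z)$. Then $(\partial_s+\mathcal L)f_s=0$. A swap on a bond $b$ changes $f_s$ by at most $|\nabla_b\psi_s|\le1$. Since $e^d-1-d\le d^2$ for $|d|\le1$,
\[
e^{\mp f_s}(\partial_s+\mathcal L)e^{\pm f_s}\le\sum_b(\nabla_b\psi_s)^2\le\sum_b(\nabla_b\psi)^2\le8\nu^2(1+\log r).
\]
Integrate over $s\in[0,t]$. The deterministic factors $e^{\pm f_0(\eta_0)}$ cancel, and
\[
Q_t(x,r)\le\exp\big(-\tfrac\nu2\log(r+1)+8t\nu^2(1+\log r)\big)\le2r^{-\nu/4}.
\]

For the second bound, let $O$ be the set of bonds that swap during $[0,t]$. Each bond belongs to $O$ independently, with probability at most $t$. Take two independent copies of the process, with sets $O$ and $O'$. They have the same number of particles in each cluster of $O\cup O'$. If at time $t$ they agree on $B$ and differ at $x$, the cluster of $x$ must leave $B\cup\{x\}$. It then contains a self-avoiding path $\Gamma$ of $r$ bonds starting at $x$. Hence
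\[
\mu(1,\xi)\mu(0,\xi)\le\sum_\Gamma\sum_{S\subset\Gamma}\P\big(\eta_t(x)=1,\,\eta_t|_B=\xi,\,S\subset O\big)\,\P\big(\eta_t(x)=0,\,\eta_t|_B=\xi,\,\Gamma\setminus S\subset O\big).
\]
Take square roots term by term, sum over $\xi$ and use Cauchy--Schwarz. This gives $Q_t(x,r)\le4\cdot3^{r-1}\,2^r\,t^{r/2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{energy}, exponential decay of $\limsup_NR_t(0,x)$ at some time implies it at all earlier times. Let $t_c$ be the supremum of the times at which it holds. All the claims follow from \eqref{compare} and Theorems \ref{lower} and \ref{upper}.
\end{proof}

\section{Generalizations}\label{s3}

We first replace the single site $x$ by an arbitrary region. We then turn to random initial conditions and to infinite volume.

\subsection{The charge in a larger region}

The Markov length is often measured with a region $A$ separated from the rest by an annulus, as in \cite{WLGG26}. The next proposition transfers Theorem \ref{lower} to that geometry.

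\begin{proposition}{\bf(Decoding the charge)}
Let $A,B,C$ be a partition of $\T_N$, and let $x\in A$ and $y\in C$. Any guess of the number of particles in $A$ at time $t$ that is based on $\eta_t|_B$ is wrong with probability at least $R_t(x,y)^2/4$. Moreover,
\[
I\big(\eta_t|_A:\eta_t|_C\,\big|\,\eta_t|_B\big)\ge R_t(x,y)^2/4.
\]
\end{proposition}

\begin{proof}
Let $(p_k)$ be the conditional law of the number of particles in $A$ given $\eta_t|_B$, and let $p^*=\max_kp_k$. Two applications of Cauchy--Schwarz give
\[
R_t(x,y)\le\E\sum_k\sqrt{p_kp_{k-1}}\le2\,\E\sqrt{1-p^*}.
\]
So $\E(1-p^*)\ge R_t(x,y)^2/4$, which is the first claim. The number of particles in $A$ is determined by $\eta_t|_{B\cup C}$. Hence the conditional mutual information is at least the mean entropy of $(p_k)$. This entropy is at least $-\log p^*\ge1-p^*$.
\end{proof}

\subsection{Random initial conditions and the infinite lattice}

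Theorem \ref{lower} holds for every random initial configuration that is almost surely $\ell$-mixed. Indeed, its constants are uniform in $\eta_0$, and we may reveal $\eta_0$ by \eqref{concave}.

Consider finally the process on $\Z^2$, started from a deterministic $\ell$-mixed configuration. Restricting this configuration to a large square and identifying opposite sides gives a $2\ell$-mixed configuration on $\T_N$. The law of $\eta_t$ in a fixed box converges as $N\to\infty$. Both $Q_t(x,r)$ and the conditional entropy $\E h(p)$ of $\eta_t(x)$ given $\eta_t|_B$ are continuous functions of that law. So our bounds for these two quantities hold on $\Z^2$ as well.

In particular, at every time the value $\eta_t(x)$ is almost surely determined by the other sites. The error made by looking only within distance $r$ is exponentially small in $r$ for $t<1/36$, and only polynomially small once $t$ is large.

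\end{document}
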